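\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\K}{\mathcal K}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Margulis systems for almost every Anosov diffeomorphism]{Margulis systems and unique ergodicity for almost every Anosov diffeomorphism with expanding center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the transitive Anosov diffeomorphisms of a closed manifold whose unstable bundle splits into a center and a strong-unstable bundle, of any dimensions. Outside an exceptional set of infinite codimension, we construct a continuous strong-unstable Margulis system and prove that the strong-unstable foliation is minimal and uniquely ergodic. The unstable topological entropy is the pressure of the center Jacobian, and the corresponding equilibrium state is the only measure of maximal unstable entropy. We assume neither an isotopy to a linear map nor dynamical coherence. These results follow from an equidistribution estimate, with an almost exponential rate, which holds on every leaf. An example on a nilmanifold shows that both the entropy formula and the existence of a Margulis system can fail on the exceptional set.
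\end{abstract}

\maketitle

\section{Introduction}

\subsection{Anosov diffeomorphisms with expanding center}
Let $M$ be a closed connected Riemannian manifold of dimension $d=d_s+d_c+d_u$, where $d_s,d_c,d_u\geq1$ are fixed. For $2\leq r\leq\infty$, let $\mathcal A^r(M)$ be the open set of transitive $C^r$ Anosov diffeomorphisms with a dominated splitting $TM=E_s\oplus E_c\oplus E_u$ of these dimensions, such that $E_s$ is the stable bundle and $E_c\oplus E_u$ is the unstable bundle. The bundle $E_u$ is tangent to the strong-unstable foliation $\mathcal W^u$. We write $\mathcal W^u(x,\delta)$ for the balls in its leaves and $\vol^u$ for the leaf volume. For $f\in\mathcal A^2(M)$, the center and strong-unstable Jacobians are the H\"older functions
$$J^c_f=-\log|\det(df|_{E_c})|,\qquad J^u_f=-\log|\det(df|_{E_u})|.$$
Given a H\"older function $\varphi$, we denote its Birkhoff sums by $S_n\varphi$, its pressure by $P(\varphi)$ and its equilibrium state by $\mu_\varphi$.

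\subsection{Unstable entropy}
The unstable topological entropy $h^u_{\mathrm{top}}(f)$ is the largest exponential growth rate of the volume of a strong-unstable ball. It is also the maximum of the unstable metric entropies $h^u_\mu(f)$ of invariant probability measures \cite{HHW}. The maximizers are called $u$-MMEs and form a set $\mathcal M^u(f)$. Maximizing $h^u_\mu(f)+\int\varphi\,d\mu$ instead gives the unstable pressure $P^u(\varphi)$ and the $u$-equilibrium states of $\varphi$ \cite{HWZ}.

Humbert \cite[Theorem 1.2]{Hu2} studied the maps $f\in\mathcal A^\infty(\mathbb T^d)$ such that either $d=3$, or $f$ is joined to its linear part by a path of partially hyperbolic diffeomorphisms. Under an orientation assumption, he proved that $h^u_{\mathrm{top}}(f)=P(J^c_f)$, that this number is determined by the linear part, and that $\mu_{J^c_f}\in\mathcal M^u(f)$. He also constructed holonomy-invariant Margulis systems on strong-unstable and center-stable leaves, and showed that the first one gives the conditionals of all $u$-MMEs. His construction needs the linear model. It also leaves open whether the $u$-MME is unique, a question raised in \cite{Hu1}.

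\subsection{Margulis systems for almost every diffeomorphism}
We remove the hypotheses on the manifold, the isotopy class and the orientations, and we prove uniqueness, for all $f$ outside a set which is small in the following sense. By a \emph{family} we mean a map $t\in[0,1]^k\mapsto f_t\in\mathrm{Diff}^2(M)$, for some $k\geq0$, which is continuous in the $C^2$ topology and Lipschitz for the $C^1$ distance.

\begin{definition}\label{def:negl}
A set $\mathcal E\subset\mathrm{Diff}^2(M)$ is \emph{negligible} if every neighborhood of the identity in $\mathrm{Diff}^\infty(M)$ carries a compactly supported probability measure $\mathbb P$ with the following property. For any family $(f_t)$, for $\mathbb P$-almost every $\Phi$, one has $f_t\circ\Phi\notin\mathcal E$ for \emph{every} $t$.
\end{definition}

The case $k=0$ says that the complement of $\mathcal E$ is prevalent, in the spirit of \cite{HSY}. In particular it is $C^r$-dense for all $2\leq r\leq\infty$. The general case says that $\mathcal E$ has infinite codimension.

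A \emph{$u$-system} $(\nu_x)_{x\in M}$ assigns a Radon measure to each strong-unstable leaf, $\nu_x$ being the measure on $\mathcal W^u(x)$. In our generality $E_s\oplus E_c$ need not be integrable. The role of the $cs$-system is therefore played by a \emph{transverse measure} of $\mathcal W^u$, that is, a family of Radon measures on all transversals which is invariant under $u$-holonomy. When center-stable leaves exist, they are among these transversals. The foliation is \emph{uniquely ergodic} if it has exactly one non-zero transverse measure up to scale.

\begin{theorem}\label{thm:main}
There is a negligible set $\mathcal E$ such that every $f\in\mathcal A^2(M)\setminus\mathcal E$ satisfies
\begin{equation}\label{eq:main}
h^u_{\mathrm{top}}(f)=P(J^c_f),\qquad \mathcal M^u(f)=\{\mu_{J^c_f}\},
\end{equation}
and has the following properties.
\begin{enumerate}
\item There is a continuous $u$-system $(\mu^u_x)$ of fully supported atomless measures such that
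$$f^*\mu^u_{f(x)}=e^{h^u_{\mathrm{top}}(f)}\mu^u_x\qquad\text{for all }x\in M.$$
Every continuous $u$-system which $f$ dilates by a constant factor is a multiple of $(\mu^u_x)$.
\item The foliation $\mathcal W^u$ is minimal and uniquely ergodic. Its transverse measure $\mu^{cs}$ satisfies $f_*\mu^{cs}=e^{h^u_{\mathrm{top}}(f)}\mu^{cs}$.
\item After normalization, $\mu_{J^c_f}$ is the local product $\mu^{cs}\otimes\mu^u$. It is the only probability measure on $M$, invariant or not, whose conditionals along $\mathcal W^u$ are proportional to the $\mu^u_x$.
\end{enumerate}
\end{theorem}

\subsection{Equidistribution of strong-unstable leaves}
Theorem \ref{thm:main} comes from a quantitative statement for general potentials. Call a $u$-system \emph{$\varphi$-conformal} if $f^*\nu_{f(x)}=e^{p-\varphi}\nu_x$ for some constant $p$ and all $x$. Let $\beta(\varphi)$ be the maximum of $\int\varphi\,d\mu$ over invariant probability measures.

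\begin{theorem}\label{thm:equi}
The negligible set $\mathcal E$ can be chosen so that the following also holds for every $f\in\mathcal A^2(M)\setminus\mathcal E$ and every H\"older function $\varphi$. A continuous, fully supported, $\varphi$-conformal $u$-system exists if and only if
\begin{equation}\label{eq:gap}
P:=P(\varphi+J^c_f)>\beta(\varphi).
\end{equation}
In that case $P^u(\varphi)=P$, and $\mu_{\varphi+J^c_f}$ is the only $u$-equilibrium state of $\varphi$. Furthermore, there are such a system $(\mu^\varphi_x)$, a probability measure $\theta_\varphi$ on $M$ and $\delta_0>0$ with the following property. For each $\sigma\in(0,1)$ there is $C>0$ such that
\begin{equation}\label{eq:equi}
\Big|e^{-nP}\!\int_{\mathcal W^u(x,\delta_0)}\!\psi\,e^{S_n(\varphi-J^u_f)}\,v\circ f^n\,d\vol^u-\mu^\varphi_x(\psi)\,\theta_\varphi(v)\Big|\leq Ce^{-n/\log n}\|\psi\|_{C^\sigma}\|v\|_{C^\sigma}
\end{equation}
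for all $n\geq3$, all $x\in M$ and all $\psi,v\in C^\sigma(M)$ with $\supp\psi\subset B(x,\delta_0/4)$. Here $\mu^\varphi_x(\psi)$ is the integral of $\psi$ over $\mathcal W^u(x,\delta_0)$.
\end{theorem}

Since $P(J^c_f+J^u_f)=0>\beta(J^u_f)$, condition \eqref{eq:gap} holds for $\varphi=0$ and for $\varphi=J^u_f$.

\subsection{Applications and examples}

\begin{corollary}\label{cor}
Let $f\in\mathcal A^2(M)\setminus\mathcal E$.
\begin{enumerate}
\item If $O\subset\mathcal W^u(x)$ is bounded and open and $\mu^u_x(\partial O)=0$, then $e^{-nh^u_{\mathrm{top}}(f)}\vol^u(f^nO)$ converges to $\mu^u_x(O)$, for a suitable normalization of the Margulis system.
\item The SRB measure is the only $u$-Gibbs measure.
\item If $f$ is smooth and preserves orientations of $E_s\oplus E_c$ and $E_u$, then $e^{h^u_{\mathrm{top}}(f)}$ is the first Pollicott--Ruelle resonance on $(d_s+d_c)$-forms.
\item If $f$ satisfies the hypotheses of \cite[Theorem 1.2]{Hu2}, then the two systems constructed there are multiples of $\mu^u$ and $\mu^{cs}$. In particular $\mu^u$ is then invariant under $cs$-holonomy.
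\end{enumerate}
\end{corollary}

One would like Theorem \ref{thm:main} to hold without exception. For uniqueness, this already fails in the setting of \cite{Hu2}. If $B\in\mathrm{SL}(2,\mathbb Z)$ is hyperbolic with positive eigenvalues, then $\nu\times\mathrm{Leb}$ is a $u$-MME of $B\times B^2$ for every $B$-invariant probability measure $\nu$. The entropy formula and the existence of the Margulis system can fail as well.

\begin{proposition}\label{prop:example}
There are a six-dimensional nilmanifold $M$ and maps $f\in\mathcal A^\infty(M)$, arbitrarily $C^\infty$-close to an automorphism, such that $h^u_{\mathrm{top}}(f)>P(J^c_f)$. These maps have no continuous, fully supported $u$-system with a constant dilation factor.
\end{proposition}

The proof also shows that $P(J^c_f)$ is not locally constant. So the topological formula for $h^u_{\mathrm{top}}(f)$ in \cite{Hu2} has no analogue in general, even outside $\mathcal E$. We do not decide whether $\mathcal E$ can be taken nowhere dense, nor whether uniqueness holds for every map isotopic to an irreducible toral automorphism.

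\subsection{Relation to earlier works}
The closest results are those of \cite{Hu1,Hu2}. They concern a smaller class of maps than Theorem \ref{thm:main} and do not give uniqueness, but they hold for every map of that class. The $u$-system of \cite{Hu2} is pulled back from the linear model through the global product structure of \cite{FPS}. Margulis systems have also been constructed for maps with a Lyapunov stable center \cite{CPZ}, near time-one maps of Anosov flows \cite{BFT}, and for maps that factor over a toral automorphism \cite{UVYY}. Buzzi, Shi, Yang and Yang \cite{BSYY} construct them on one-dimensional expanding foliations under a hypothesis of homogeneous exponential growth. For us, uniform growth of all leaves is the main thing to be proved.

When the center expands, the Hopf argument does not give uniqueness. For $u$-Gibbs measures and a one-dimensional center, this difficulty has been addressed by measure rigidity \cite{Ka,ALOS,EPZ}, and minimality of $\mathcal W^u$ is studied in \cite{ACW}. We do not use these methods.

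Instead, we perturb $f$ independently in many cells of almost exponentially small size. The integral in \eqref{eq:equi} is a sum over the cells met by the leaf. Few orbits of length $n$ return to their initial cell, so this sum is close to a smoothed version of itself, to which the Ruelle--Perron--Frobenius theorem applies. The probability of failure is small enough to treat all leaves at once. The error is first measured against the unknown maximal growth of leaves, and a bootstrap then shows that this growth is $O(e^{nP})$.

Several ingredients have precedents. Randomness was used to obtain regularity transverse to strong foliations by Ledrappier and Young \cite{LY}, for random compositions, and by Tsujii \cite{Ts}, for surface endomorphisms. Product measures on spaces of perturbations appear in \cite{Ts,KH}. Lemma \ref{lem:conc} is a variant of Chatterjee's use of Stein's method \cite{Ch}. The transverse measure is obtained by averaging along leaves, as in \cite{Pl}. Proposition \ref{prop:example} starts from the Borel--Smale automorphism \cite{Sm}.

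\subsection{Plan of the paper}
Section \ref{sec:prelim} collects facts valid for every $f$. Section \ref{sec:random} contains the probabilistic estimate. Theorem \ref{thm:equi} is proved in \S\ref{sec:u} and Theorem \ref{thm:main} in \S\ref{sec:cs}. Corollary \ref{cor} and Proposition \ref{prop:example} are proved in \S\ref{sec:last}.

\section{Preliminaries}\label{sec:prelim}

We embed $M$ isometrically in some $\mathbb R^N$. Distances, diameters and balls $B(x,\delta)$ are Euclidean unless stated otherwise. An integral over a submanifold is taken with respect to its volume when no measure is indicated.

\subsection{Approximate plaques}\label{sec:plaques}
Let $\mathcal C\subset\mathcal A^2(M)$ be compact and let $g\in\mathcal C$. A $C^1$ submanifold $\Sigma$ of dimension $d_u$ is \emph{$\eps$-unstable} for $g$ if its tangent spaces make an angle at most $\eps$ with $E_u$. An \emph{$\eps$-plaque} $W$ is an intrinsic ball of radius $\delta_0$ in such a submanifold, whose concentric ball $2W$ of radius $2\delta_0$ is relatively compact in it. The $0$-plaques are the balls $W_g(x):=\mathcal W^u_g(x,\delta_0)$.

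There are positive constants $\eps_0,\delta_0,\lambda,\vartheta,C$, depending only on $\mathcal C$, such that the following holds for $\eps\leq\eps_0$.
\begin{enumerate}
\item[(G1)] The space $E_u(x)$ and the number $J^u_g(x)$ are $\vartheta$-H\"older functions of $(g,x)\in\mathcal C\times M$, for the $C^1$ distance on $\mathcal C$.
\item[(G2)] If $\Sigma$ is $\eps$-unstable and $0\leq j\leq l$, then $g^l\Sigma$ is $Ce^{-\lambda l}\eps$-unstable, and $g^{-j}$ multiplies lengths in $g^l\Sigma$ by at most $Ce^{-\lambda j}$. The Jacobian of $g^l|_\Sigma$ is within a factor $C$ of $e^{-S_lJ^u_g}$.
\item[(G3)] On a relatively compact ball of radius at most $3\delta_0$ in an $\eps$-unstable submanifold, the intrinsic distance is at most twice the Euclidean one. If the center of an $\eps$-plaque $W$ is within $\eps$ of $x$, then $2W$ is the image of an open subset of $\mathcal W^u_g(x,3\delta_0)$ by an embedding which is $C\eps^\vartheta$-close to the inclusion in $C^1$.
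\end{enumerate}
These are standard consequences of domination and of the contraction of the graph transform, see \cite{HPS,Pe}. For the H\"older bounds, one iterates backwards a small multiple of $\log(1/\eps)$ times, so that the objects compared stay in a common unstable cone, and then applies the graph transform. We fix $l_0$ with $Ce^{-\lambda l_0}\leq1/8$. We also fix $R\geq\lambda$ such that $e^R$ is a Lipschitz constant of $g^{\pm1}$ for all $g\in\mathcal C$.

Throughout, $\chi$ and $\varphi$ are H\"older functions related by $\varphi=\chi+J^u_g$, and we put
$$\K v=e^\chi\,v\circ g,\qquad V_l=V_l(g,\chi)=\sup_{x\in M}\int_{W_g(x)}e^{S_l\chi}.$$
The integrand in \eqref{eq:equi} is thus $\psi\,\K^nv$. The constants below are uniform for $\chi$ in a bounded subset of a H\"older space.

\begin{lemma}\label{lem:cover}
Let $W$ be an $\eps$-plaque and $l\geq l_0$. Then $g^lW$ is covered by finitely many $\eps$-plaques $W_i$ with $2W_i\subset g^l(2W)$ and
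$$\sum_iw_i\leq C\int_{2W}e^{S_l\chi},\qquad\text{where } w_i:=\sup_{g^{-l}(2W_i)}e^{S_l\varphi}.$$
For any cover of $g^lW$ by $\eps$-plaques with $2W_i\subset g^l(2W)$, any Borel set $E\subset W$ and any $k\geq l$,
\begin{equation}\label{eq:split}
\int_Ee^{S_k\chi}\leq C\sum_iw_i\int_{W_i\cap g^lE}e^{S_{k-l}\chi}.
\end{equation}
\end{lemma}

\begin{proof}
Center the $W_i$ at a maximal subset of $g^lW$ which is $\delta_0$-separated for the intrinsic distance of $g^l(2W)$. The choice of $l_0$ gives $2W_i\subset g^l(2W)$. By (G2), the oscillation of $S_l\varphi$ on $g^{-l}(2W_i)$ is bounded, and $g^l$ pushes $e^{S_l\chi}\vol$ to a measure comparable to $e^{S_l\varphi\circ g^{-l}}\vol$. This gives \eqref{eq:split}. It also gives the first inequality, because the balls of radius $\delta_0/2$ around the centers are disjoint.
\end{proof}

The same comparison, applied to the definition of the unstable pressure by separated sets \cite{HWZ}, shows that
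\begin{equation}\label{eq:Pu}
P^u(\varphi)=\sup_{x\in M}\limsup_{n\to\infty}\frac1n\log\int_{W_g(x)}e^{S_n\chi}.
\end{equation}
The foliation $\mathcal W^u$ is absolutely continuous, with densities bounded above and below \cite[Chapter 7]{Pe}. Hence
\begin{equation}\label{eq:abs}
C^{-1}\inf_x\int_{W_g(x)}e^{S_n\chi}\leq\int_Me^{S_n\chi}\leq CV_n.
\end{equation}

\subsection{The center Jacobian and the growth of smooth densities}
The next lemma is a classical form of the Ruelle--Perron--Frobenius theorem. Note that $J^c_f+J^u_f$ is cohomologous to the potential of the SRB measure.

\begin{lemma}\label{lem:RPF}
Let $f\in\mathcal A^2(M)$, $\chi=\varphi-J^u_f\in C^\sigma(M)$ and $P=P(\varphi+J^c_f)$. There are a non-zero finite measure $\Lambda$, a probability measure $\theta_\varphi$ and $C,\kappa>0$ such that for all $T,v\in C^\sigma(M)$ and $n\geq0$,
$$\Big|e^{-nP}\int_MT\,\K^nv-\Lambda(T)\theta_\varphi(v)\Big|\leq Ce^{-\kappa n}\|T\|_{C^\sigma}\|v\|_{C^\sigma}.$$
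In particular $\theta_\varphi(\K v)=e^P\theta_\varphi(v)$.
\end{lemma}

\begin{proof}
Code $f$ by a mixing subshift of finite type, and assume that $T$ and $v$ have norm one. Write $\chi=\chi^++b-b\circ f$, where $b$ and $\chi^+$ are H\"older and $\chi^+$ depends only on the future $y$. Let $j$ be a function of $y$ cohomologous to $J^c_f+J^u_f$. Let $\ell$ be the probability measure on futures fixed by the dual of the transfer operator of $j$. Conditioned on a past $a$, the volume has a density $r_a(y)$ with respect to $\ell$, and the $r_a$ are uniformly H\"older; see \cite{Si} and \cite[Chapters 1 and 4]{Bo}.

Let $\mathcal L$ be the transfer operator of $\chi^++j-P$. By the Ruelle--Perron--Frobenius theorem, $\mathcal L^iF=\ell'(F)h+O(e^{-\kappa i}\|F\|)$ uniformly for H\"older $F$, where $h>0$ and $\ell'$ is a fully supported probability measure.

Freezing the coordinates before time $-k$, write $ve^{-b}=v_k\circ f^{-k}+O(e^{-\kappa k})$, where $v_k$ depends only on the future. For $k\leq n$, if $\mathbb E_a$ denotes the integral over pasts,
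\begin{align*}
e^{-nP}\int_MT\,\K^nv&=\mathbb E_a\int\mathcal L^{n-k}\big((Te^b)(a,\cdot)\,r_a\big)\,e^{S_k\chi^+-kP}v_k\,d\ell+O(e^{-\kappa k})\\
&=\Lambda(T)\,\theta_k(v)+O(e^{-\kappa k}+e^{-\kappa(n-k)}).
\end{align*}
Here $\Lambda(T)=\mathbb E_a\ell'((Te^b)(a,\cdot)r_a)$ and $\theta_k(v)=\int h\,e^{S_k\chi^+-kP}v_k\,d\ell$. These functionals are positive, and $\theta_k(1)$ is bounded below. Taking $T=1$ and $n\to\infty$ shows that $\theta_k(v)$ converges at the rate $e^{-\kappa k}$. It remains to take $k=\lfloor n/2\rfloor$, to normalize the limit and to decrease $\kappa$.
\end{proof}

We will also use that $s\mapsto P(\varphi_0+s\varphi_1)$ is differentiable for H\"older $\varphi_0,\varphi_1$, with derivative $\int\varphi_1\,d\mu_{\varphi_0}$ at $0$. This function is strictly convex unless $\varphi_1$ is cohomologous to a constant \cite{Ru}.

\subsection{Measures on leaves and on transversals}
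A $u$-system $\nu$ is \emph{continuous} if, in every foliation box, the integral of a compactly supported continuous function over a local leaf depends continuously on the local leaf. Suppose that $\nu$ is also fully supported. Then leaf balls of a fixed radius have masses bounded above and below. If $\mathfrak t$ is a transverse measure, integrating $\nu$ against $\mathfrak t$ in foliation boxes defines a finite measure $\mathfrak t\otimes\nu$ on $M$. By uniqueness of disintegrations, $\mathfrak t\mapsto\mathfrak t\otimes\nu$ is a bijection onto the finite measures whose conditionals along $\mathcal W^u$ are proportional to $\nu$.

\begin{lemma}\label{lem:nec}
Let $f\in\mathcal A^2(M)$, and let $\nu$ be a continuous, fully supported $u$-system with $f^*\nu_{f(x)}=e^{p-\varphi}\nu_x$. Then $p=P^u(\varphi)=P(\varphi+J^c_f)>\beta(\varphi)$, and $\nu$ has no atoms.
\end{lemma}

\begin{proof}
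Let $B$ be a leaf ball of radius between $\delta_0/2$ and $\delta_0$, and let $y\in f^{-n}B$. By bounded distortion,
\begin{equation}\label{eq:gibbs}
\nu_y(f^{-n}B)\asymp e^{S_n\varphi(y)-np}\asymp e^{-np}\int_{f^{-n}B}e^{S_n\chi}.
\end{equation}
Summing over maximal separated sets, as in Lemma \ref{lem:cover}, gives $\int_{W_f(x)}e^{S_n\chi}\asymp e^{np}$ uniformly in $x$. The two equalities follow from \eqref{eq:Pu}, \eqref{eq:abs} and Lemma \ref{lem:RPF}.

Let $B_n=f^{-n}W_f(f^ny)$. The set $f^{n+l_0}B_n$ contains $W_f(f^{n+l_0}y)$ together with a disjoint plaque at bounded leaf distance. By \eqref{eq:gibbs}, $\nu_y(B_n)\geq(1+c)\nu_y(B_{n+l_0})$ for a constant $c>0$. So $\nu_y(B_n)\asymp e^{S_n\varphi(y)-np}$ decays exponentially, uniformly in $y$. This proves the remaining claims.
\end{proof}

\section{Random perturbations}\label{sec:random}

\subsection{The random diffeomorphism and the main estimate}
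For $n\geq3$, let
$$n'=\Big\lceil\frac n{\log n}\Big\rceil,\qquad\rho_n=\exp\Big(-\frac n{(\log n)^{1/2}}\Big),\qquad a_n=\exp\Big(-\frac n{(\log n)^{1/4}}\Big).$$
For every $K>0$ and all large $n$,
\begin{equation}\label{eq:scales}
e^{-n}\leq a_n^K,\qquad a_n\leq\rho_n^K,\qquad\rho_n\leq e^{-Kn'}.
\end{equation}
Let $\Gamma_n$ be a maximal $\rho_n$-separated subset of $M$. Fix a smooth function $b:\mathbb R^N\to[0,1]$ which equals $1$ on the closed unit ball and is supported in $B(0,2)$. Let $\omega=(\omega_{n,c})$, for $n\geq n_*$ and $c\in\Gamma_n$, be independent random vectors in the closed unit ball of $\mathbb R^N$, with a common density $\varrho\in C_c^\infty(B(0,1))$. If $\pi$ is the nearest point projection onto $M$, set
$$\Phi_\omega(y)=\pi\Big(y+\sum_{n\geq n_*}a_n\sum_{c\in\Gamma_n}b\Big(\frac{y-c}{\rho_n}\Big)\omega_{n,c}\Big).$$
The $n$-th term has $C^r$ norm at most $C_ra_n\rho_n^{-r}$, which is summable for every $r$. So if $n_*$ is large, the maps $\Phi_\omega$ form a compact subset of any prescribed neighborhood of the identity in $\mathrm{Diff}^\infty(M)$. The law of $\Phi_\omega$ is the measure $\mathbb P$ of Definition \ref{def:negl}.

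Fix a family $(f_t)$, and let $\mathcal G$ be the compact set of all maps $f_t\circ\Phi_\omega$. Let $\mathcal C_0\subset\mathcal G\cap\mathcal A^2(M)$ be compact. We apply \S\ref{sec:plaques} to a compact neighborhood $\mathcal C$ of $\mathcal C_0$ in $\mathcal G\cap\mathcal A^2(M)$. Fix also $\sigma,\gamma\in(0,1)$ and $L\geq1$. In this section, constants may depend on all these data. For $g\in\mathcal C$ and $\|\chi\|_{C^\sigma}\leq L$, define the bounded quantity
$$p_n(g,\chi)=\max\Big\{\frac1{n'}\log V_{n'}(g,\chi),\ \gamma+\frac1{n'}\max_MS_{n'}\varphi\Big\}.$$

\begin{proposition}\label{prop:key}
There are $\eta,C>0$ such that, almost surely, the following holds for all large $n$. Let $t$ be such that $g=f_t\circ\Phi_\omega\in\mathcal C_0$. Let $x\in M$, and let $\chi,\psi,v$ have $C^\sigma$ norms at most $L$, with $\supp\psi\subset B(x,\delta_0/4)$. Then there is a function $T$ with $\|T\|_{C^1}\leq Ca_n^{-N-1}$ such that
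$$\Big|\int_{W_g(x)}\psi\,\K^nv-\int_MT\,\K^{n-1}v\Big|\leq\rho_n^\eta\,e^{np_n(g,\chi)}.$$
\end{proposition}

In the rest of the section, $n$ is large and we write $\rho,a,\Gamma$ for $\rho_n,a_n,\Gamma_n$. The notation $X\lessapprox Y$ means $X\leq e^{Cn'}Y$. It absorbs the factors $n^C$ and $C^{n/n'}$, and by \eqref{eq:scales} it loses less than any power of $\rho$.

\subsection{Two lemmas}
The first lemma says that the orbits which visit a given small ball, or which return close to their starting point, carry little weight.

\begin{lemma}\label{lem:weight}
There is $\alpha>0$ with the following property. Let $g\in\mathcal C$, $\|\chi\|_{C^\sigma}\leq L$ and $p=p_n(g,\chi)$. Let $W$ be a $\rho$-plaque, and put $\mathfrak m(E)=e^{-np}\int_Ee^{S_n\chi}$ for $E\subset W$. Then $\mathfrak m(W)\lessapprox1$, and for all $\xi\in M$ and $\delta>0$,
\begin{align*}
\mathfrak m\{y:|g^ly-\xi|\leq\delta\}&\lessapprox\delta^\alpha\qquad(0\leq l\leq n),\\
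\mathfrak m\{y:|g^ly-y|\leq\delta\}&\lessapprox\delta^\alpha\qquad(1\leq l\leq n).
\end{align*}
Moreover, $p$ changes by $O(1/n')$ when $g$ changes by at most $\sqrt a$ in $C^1$ and $\chi$ changes by at most $1/n$ in $C^0$.
\end{lemma}

\begin{proof}
By (G3) and \eqref{eq:scales}, a $\rho$-plaque stays extremely close to a true leaf for $2n'$ iterates. Hence $\int_{2W}e^{S_l\chi}\leq CV_l$ for $l\leq2n'$. By (G1), the true plaques of a map $\sqrt a$-close to $g$ are $\rho$-plaques for $g$. The Birkhoff sums of length $n'$ for the two maps and the two potentials differ by $O(1)$. This gives the last assertion.

Write $l\in[l_0,n]$ as $l_1+jn'$ with $l_0\leq l_1<l_0+n'$, and apply Lemma \ref{lem:cover} successively to these $j+1$ blocks. We obtain a cover of $g^lW$ by $\rho$-plaques $W_i$ with
\begin{equation}\label{eq:sumw}
\sum_iw_i\leq CV_{l_1}(CV_{n'})^j\lessapprox e^{lp}.
\end{equation}
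By \eqref{eq:split}, $\int_We^{S_k\chi}\lessapprox e^{kp}$ for every $\rho$-plaque and every $k\leq n$.

We claim that if $E\subset W$ has diameter at most $\delta$, then
\begin{equation}\label{eq:small}
\int_Ee^{S_k\chi}\lessapprox\delta^\alpha e^{kp}\qquad(0\leq k\leq n).
\end{equation}
We may assume that $\delta$ is small. Let $R_1\geq R$ be a uniform bound for $|\chi|+|p|$, and let $q=\lfloor\log(1/\delta)/(2R_1)\rfloor$. If $k\leq q$, the integral is at most $C\delta e^{qR_1}e^{kp}\leq C\delta^{1/2}e^{kp}$. Suppose that $k>q$. The set $g^qE$ has intrinsic diameter at most $2\delta^{1/2}$, so it lies in one $\rho$-plaque $W'$. The definition of $p$ gives $\max S_q\varphi\leq q(p-\gamma)+Cn'$. Therefore
$$\int_Ee^{S_k\chi}\leq Ce^{\max S_q\varphi}\int_{W'}e^{S_{k-q}\chi}\lessapprox e^{-q\gamma}e^{kp}.$$
This proves \eqref{eq:small} with $\alpha=\min\{1/2,\gamma/(2R_1)\}$.

Now let $E$ be one of the two sets in the statement, with $l\geq l_0$. Then $W_i\cap g^lE$ has diameter at most $3\delta$. This is clear for the first set. For the second, if $y_1,y_2\in E\cap g^{-l}W_i$, then (G2) and (G3) give
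$$|g^ly_1-g^ly_2|\leq2\delta+|y_1-y_2|\leq2\delta+\tfrac14|g^ly_1-g^ly_2|.$$
We conclude by \eqref{eq:split}, \eqref{eq:sumw} and \eqref{eq:small}. If $l<l_0$, the first set has diameter $O(\delta)$, and the second is contained in $\{y:|g^{ll_0}y-y|\leq C\delta\}$. Both cases have already been treated.
\end{proof}

\begin{lemma}\label{lem:conc}
Let $F$ and $\Delta_c$ be functions of finitely many independent variables $\omega_c$, and let $0<\eps\leq B$. Assume that:
\begin{enumerate}
\item changing one variable changes $F$ by at most $\eps$;
\item each $\Delta_c$ has mean zero in $\omega_c$ when the other variables are fixed;
\item $\sum_c|\Delta_c|\leq B$ and $|F-\sum_c\Delta_c|\leq\eps$.
\end{enumerate}
Then $\mathbb P(|F|\geq u)\leq2e^2\exp(-u/\sqrt{B\eps})$ for all $u>0$.
\end{lemma}

\begin{proof}
Let $F_c$ be obtained from $F$ by giving $\omega_c$ a fixed value, and let $H(s)=\mathbb Ee^{sF}$. For $0\leq s\leq1/\eps$,
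$$H'(s)\leq\eps H(s)+\sum_c\mathbb E\big[\Delta_c(e^{sF}-e^{sF_c})\big]\leq(\eps+2B\eps s)H(s).$$
Hence $H(1/\sqrt{B\eps})\leq e^2$. Apply Markov's inequality, and repeat the argument for $-F$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
The leaves of $g$ themselves depend on the random variables. We first remove this dependence by conditioning.

\medskip\noindent\textbf{Freezing the past of a leaf.}
Fix $n$, $t$, $x$ and a triple $(\chi,\psi,v)$ of norms at most $L$, with $\supp\psi\subset B(x,\delta_0/3)$. Fix also a set $\mathcal O\subset\Gamma$ with at most $n^2+1$ elements. Put
$$\tau=\frac\lambda{4R},\qquad m=\Big\lfloor\frac{\log(1/\rho)}{2R}\Big\rfloor.$$
Call $c\in\Gamma$ \emph{free} if $\mathrm{dist}(c,\mathcal O)>\rho^\tau$. We condition on all the variables except the $\omega_c:=\omega_{n,c}$ with $c$ free. Until the last step, $\omega$ denotes these free variables and $g_\omega$ denotes the resulting map $f_t\circ\Phi$. The maps $g_\omega$ are $Ca/\rho$-close to each other in $C^1$. They coincide on the $\rho^\tau/2$-neighborhood $U$ of $\mathcal O$. We assume that
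\begin{equation}\label{eq:relevant}
d_{C^2}(g_0,\mathcal C_0)\leq1/n,\qquad\mathrm{dist}(g_0^{-l}x,\mathcal O)\leq\rho\quad(0\leq l\leq n^2).
\end{equation}
Then all the $g_\omega$ belong to $\mathcal C$ and share this piece of backward orbit. Put $p=p_n(g_0,\chi)$. By the last assertion of Lemma \ref{lem:weight}, the estimates of that lemma hold for every $g_\omega$ with this value of $p$.

Define
$$D=g_0^{-m}\mathcal W^u_{g_0}(x,3\delta_0),\qquad\Sigma_\omega=g_\omega^mD.$$
The disk $D$ does not depend on $\omega$. For $0\leq j\leq n^2-m$, the disk $g_0^{-j}D$ has diameter at most $Ce^{-\lambda m}\leq C\rho^{2\tau}$, so it lies in $U$. It follows that $g_\omega^{-j}D=g_0^{-j}D$. By (G1) this disk is $\rho$-unstable for $g_\omega$. By (G2), the disks $g_\omega^iD$ with $i\geq0$ are then $e^{-\lambda n^2/2}$-unstable for $g_\omega$.

Finally, $g_\omega^mg_0^{-m}$ fixes $x$, and it is $\rho$-close to the identity in $C^1$ by \eqref{eq:scales}. So $\Sigma_\omega$ contains an $e^{-\lambda n^2/2}$-plaque centered at $x$, and this plaque contains $\Sigma_\omega\cap B(x,\delta_0/3)$.

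\medskip\noindent\textbf{Resampling the first step.}
Partition $M$ into Borel sets $Q_c\subset\overline B(c,\rho)$, for $c\in\Gamma$. For $c$ free, let $g_\omega^{c,z}$ be the map obtained from $g_\omega$ by replacing $\omega_c$ with $z$. Let $\K_\omega$ be the operator of $(g_\omega,\chi)$, and set
\begin{align*}
I(\omega)&=\int_{\Sigma_\omega}\psi\,\K_\omega^nv,\\
\overline I(\omega)&=\sum_{c\text{ free}}\int\Big(\int_{\Sigma_\omega\cap Q_c}\psi\,e^\chi\,(\K_\omega^{n-1}v)\circ g_\omega^{c,z}\Big)\varrho(z)\,dz,\\
F(\omega)&=e^{-np}\big(I(\omega)-\overline I(\omega)\big).
\end{align*}
For $y\in Q_c$ we have $g^{c,z}_\omega(y)=f_t(\pi(u+az))$, where $u\in\mathbb R^N$ does not depend on $z$. The map $\pi$ is a submersion and $f_t$ is a $C^2$ diffeomorphism. So when $z$ has density $\varrho$, this point has a density on $M$ of $C^1$ norm at most $Ca^{-N-1}$. Integrating in $y$, we get
\begin{equation}\label{eq:T}
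\overline I(\omega)=\int_MT\,\K_\omega^{n-1}v,\qquad\|T\|_{C^1}\leq Ca^{-N-1}.
\end{equation}

\medskip\noindent\textbf{The weight of exceptional trajectories.}
Both $I$ and $\overline I$ are integrals of the function
$$\psi(y_0)\,e^{\chi(y_0)+\dots+\chi(y_{n-1})}\,v(y_n)$$
over trajectories $(y_l)_{-m\leq l\leq n}$ with $y_{-m}\in D$. In $I$ these are the orbits of $g_\omega$. In $\overline I$, the single step $y_0\mapsto y_1$ is performed by $g^{c,z}_\omega$ instead. Let $\mathfrak m_\omega$ be the sum of the two underlying measures on trajectories, restricted to $y_0\in B(x,\delta_0/3)$ and multiplied by $e^{\chi(y_0)+\dots+\chi(y_{n-1})-np}$. We claim that for every $\omega$ its total mass is $\lessapprox1$, and that for all $\xi\in M$,
\begin{align}
\mathfrak m_\omega\{|y_l-\xi|\leq\delta\}&\lessapprox\delta^\alpha&&(0\leq l\leq n,\ \delta\geq\rho),\label{eq:w1}\\
\mathfrak m_\omega\{|y_l-\xi|\leq2\rho\}&\lessapprox\rho^{\alpha/2}&&(-m\leq l\leq n),\label{eq:w2}\\
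\mathfrak m_\omega\{|y_l-y_0|\leq3\rho\}&\lessapprox\rho^\alpha&&(-m\leq l\leq n,\ l\neq0).\label{eq:w3}
\end{align}

Consider first the total mass and the case $l\geq0$. For the trajectories of $I$, this is Lemma \ref{lem:weight}. For those of $\overline I$, split the free points into a bounded number of $5\rho$-separated classes. Fix a class and a value $z$, and let $\hat g$ be obtained by replacing $\omega_c$ with $z$ for all $c$ in the class. Then $\hat g=g_\omega^{c,z}$ on $Q_c$ for these $c$. The corresponding trajectories satisfy $y_l=g_\omega^l(\Theta y_0)$ for $l\geq1$, where $\Theta=g_\omega^{-1}\hat g$ is $\sqrt a$-close to the identity in $C^1$. By (G1), the set $\Theta(\Sigma_\omega\cap B(x,\delta_0/3))$ lies in a $\rho$-plaque. We apply Lemma \ref{lem:weight} to this plaque, integrate in $z$ and sum over the classes.

Now let $-m\leq l<0$. If $|y_l-\xi|\leq2\rho$, then $y_0$ lies in a ball of radius $2\rho e^{Rm}\leq2\rho^{1/2}$. So \eqref{eq:w2} follows from \eqref{eq:w1}. If $l\leq-l_0$, then $g_\omega^l$ is $\frac14$-Lipschitz on $\Sigma_\omega$, so the points $y_0$ with $|y_l-y_0|\leq3\rho$ form a set of diameter $O(\rho)$. For $-l_0<l<0$ the same is true, as one sees by replacing $l$ with $ll_0$. So \eqref{eq:w3} follows from \eqref{eq:w1} too.

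\medskip\noindent\textbf{Concentration.}
We check the hypotheses of Lemma \ref{lem:conc}, parametrizing trajectories by $y_{-m}\in D$ (and by $z$). The variable $\omega_c$ affects the maps only in $B(c,2\rho)$. A trajectory which never visits $\overline B(c,2\rho)$ is therefore unchanged when $\omega_c$ changes, and so is the volume element of $\Sigma_\omega$ at $y_0$. We bound the other trajectories by \eqref{eq:w2}, before and after the change. Thus $F$ changes by $\lessapprox\rho^{\alpha/2}$.

For $c$ free, let $I_c(z)$ be the inner integral in the definition of $\overline I$, restricted to the trajectories such that $y_l\notin\overline B(c,2\rho)$ for all $l\neq0$. For the same reason, the function $I_c$ does not depend on $\omega_c$. Hence
$$\Delta_c=e^{-np}\Big(I_c(\omega_c)-\int I_c(z)\varrho(z)\,dz\Big)$$
has mean zero in $\omega_c$. The trajectories in $I_c(\omega_c)$ are true orbits of $g_\omega$, so the bound on the total mass gives $\sum_c|\Delta_c|\lessapprox1$.

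Only two kinds of trajectories contribute to $F-\sum_c\Delta_c$. Either $y_0\in Q_c$ with $c$ not free, in which case $\mathrm{dist}(y_0,\mathcal O)\leq2\rho^\tau$, or $|y_l-y_0|\leq3\rho$ for some $l\neq0$. By \eqref{eq:w1} and \eqref{eq:w3}, $|F-\sum_c\Delta_c|\lessapprox\rho^{\tau\alpha}$.

As $\tau\leq1/2$, Lemma \ref{lem:conc} applies with $B\eps\lessapprox\rho^{\tau\alpha}$. Setting $\eta_0=\tau\alpha/5$, we obtain, for each conditioning which satisfies \eqref{eq:relevant},
\begin{equation}\label{eq:tail}
\mathbb P(|F|\geq\rho^{\eta_0})\leq2e^2\exp(-\rho^{-\eta_0}).
\end{equation}

\medskip\noindent\textbf{All leaves, parameters and test functions.}
Let $\eta=\eta_0\sigma/(8d)$. Let $t$ and $x$ range over $e^{-n^2}$-dense sets of cardinality $e^{O(n^2)}$, and let $\mathcal O$ be arbitrary. This gives $e^{O(n^3)}$ choices. For small $\delta$, any subset of the ball of radius $L$ in $C^\sigma(M)$ has a $C^0$ $\delta$-net with at most $\exp(\delta^{-2d/\sigma})$ elements: round the values on a grid of mesh comparable to $\delta^{1/\sigma}$. For each $x$, let $\chi,\psi,v$ range over such nets with $\delta=\rho^{2\eta}$. This gives at most $\exp(3\rho^{-\eta_0/2})$ triples. By \eqref{eq:tail} and the Borel--Cantelli lemma, almost surely, for all large $n$, one has $|F|\leq\rho^{\eta_0}$ for all these choices for which \eqref{eq:relevant} holds.

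Let now $t,x,\chi,\psi,v$ be as in the statement, and let $t_1,x_1$ be the nearest points of the two finite sets. Let $g_1=f_{t_1}\circ\Phi_\omega$. Choose $\mathcal O$ so that $g_1^{-l}x_1$ is within $\rho$ of $\mathcal O$ for $0\leq l\leq n^2$. Setting the free variables to zero does not change this orbit, so \eqref{eq:relevant} holds.

Replacing $(\chi,\psi,v)$ with the nearest triple of the nets changes $I-\overline I$ by $\lessapprox\rho^{2\eta}e^{np}$, by the bound on the total mass. The disk $\Sigma_\omega$ contains an $e^{-\lambda n^2/2}$-plaque of $g_1$ centered at $x_1$. By (G1) and (G3), this plaque is $e^{-n^2/C}$-close in $C^1$ to the leaf of $g$ through $x$. The integrands have H\"older norms at most $e^{Cn}$. So replacing $(g_1,\Sigma_\omega)$ with $(g,W_g(x))$ in $I$, and $g_1$ with $g$ on the right-hand side of \eqref{eq:T}, costs at most $e^{Cn-n^2/C}$. Finally, $e^{np}\lessapprox e^{np_n(g,\chi)}$ by Lemma \ref{lem:weight}. The total error is $\lessapprox\rho^{2\eta}e^{np_n(g,\chi)}$, which proves the proposition. \qed

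\section{The $u$-Margulis system}\label{sec:u}

Let $\mathcal E$ be the set of maps in $\mathcal A^2(M)$ for which some conclusion of Theorem \ref{thm:main} or Theorem \ref{thm:equi} fails. Fix a family $(f_t)$. The set $\mathcal G\cap\mathcal A^2(M)$ is a countable union of compact sets $\mathcal C_0$. Almost surely, Proposition \ref{prop:key} holds for all of them and for all rational $\sigma,\gamma,L$. We fix such an $\omega$, and any $t$ such that $f:=f_t\circ\Phi_\omega\in\mathcal A^2(M)$. We have to show that $f\notin\mathcal E$. From now on constants depend on $f$.

\subsection{Bounding the growth of leaves}
Let $\varphi$ satisfy \eqref{eq:gap}, let $\chi=\varphi-J^u_f$, and take $\sigma$ so small that $\chi\in C^\sigma$. Choose $\gamma<P-\beta(\varphi)$ and put
$$s(n)=\frac1n\log^+(e^{-nP}V_n).$$
This sequence is bounded. Since $\frac1k\max S_k\varphi\to\beta(\varphi)$, we have $p_n(f,\chi)\leq P+s(n')$ for large $n$. Write $\rho_n^\eta=e^{-n\eps_n}$, so that $\eps_n=\eta/\sqrt{\log n}$.

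Suppose that $\theta_\varphi(v)=0$. By Lemma \ref{lem:RPF} and \eqref{eq:scales}, the term containing $T$ in Proposition \ref{prop:key} is $O(e^{n(P-\kappa/2)})$. So for all $n\geq3$, all $x$ and all $\psi$ supported in $B(x,\delta_0/4)$,
\begin{equation}\label{eq:kernel}
e^{-nP}\Big|\int_{W_f(x)}\psi\,\K^nv\Big|\leq Ce^{n(s(n')-\eps_n)}\|\psi\|_{C^\sigma}\|v\|_{C^\sigma}.
\end{equation}
This applies to $v=e^{-P}\K1-1$. Setting $A_n(x,\psi)=e^{-nP}\int_{W_f(x)}\psi\,e^{S_n\chi}$, we get
\begin{equation}\label{eq:cauchy}
|A_{n+1}(x,\psi)-A_n(x,\psi)|\leq Ce^{n(s(n')-\eps_n)}\|\psi\|_{C^\sigma}.
\end{equation}

\begin{lemma}\label{lem:boot}
One has $s(n)<\eps_n/2$ for all large $n$.
\end{lemma}

\begin{proof}
Sum \eqref{eq:cauchy}, and cover each plaque by a bounded number of bump functions. This gives
$$e^{-nP}V_n\leq C+C\sum_{k=3}^{n-1}e^{k(s(k')-\eps_k)}.$$
Call $n$ \emph{bad} if $s(n)\geq\eps_n/2$. Let $n$ be bad and larger than a suitable constant $n_0$. Then some $k<n$ satisfies
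$$k(s(k')-\eps_k)\geq ns(n)-2\log n.$$
As $s$ is bounded, this forces $k\geq n/(C\sqrt{\log n})$. Hence $k\eps_k/2\geq2\log n$, and we obtain
$$s(k')\geq s(n)+\eps_n/2,\qquad n/(\log n)^2\leq k'<n.$$
The second relation gives $\eps_{k'}\leq2\eps_n$, so $k'$ is bad. It also gives
$$(\log n)^{1/4}-(\log k')^{1/4}\leq\frac{C\log\log n}{(\log n)^{3/4}}\leq\frac{\eps_n}2.$$
Thus the quantity $s(n)+(\log n)^{1/4}$ does not decrease when we pass from $n$ to the smaller bad integer $k'$. Repeating this until we reach an integer at most $n_0$, we find $(\log n)^{1/4}\leq\sup s+(\log n_0)^{1/4}$. So there are only finitely many bad integers.
\end{proof}

\subsection{Proof of Theorem \ref{thm:equi}}
Condition \eqref{eq:gap} is necessary by Lemma \ref{lem:nec}. Assume that it holds.

\medskip\noindent\textbf{Convergence.}
Since $\eps_{n'}/\eps_n\to1$, Lemma \ref{lem:boot} shows that the exponential factor in \eqref{eq:kernel} and \eqref{eq:cauchy} is $O(e^{-n\eps_n/4})$. The sum of these bounds from $n$ onwards is $O(e^{-n/\log n})$. Therefore
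\begin{equation}\label{eq:upper}
V_n\leq Ce^{nP},
\end{equation}
and $A_n(x,\psi)$ converges uniformly. So on each leaf, the positive measures $e^{S_n\chi-nP}\vol^u$ converge vaguely to a Radon measure $\mu^\varphi_x$. The system $(\mu^\varphi_x)$ is continuous, as a uniform limit of continuous systems. The identity
$$f^*(e^{S_n\chi}\vol^u)=e^{-\varphi}e^{S_{n+1}\chi}\vol^u$$
gives $f^*\mu^\varphi_{f(x)}=e^{P-\varphi}\mu^\varphi_x$. To obtain \eqref{eq:equi}, apply \eqref{eq:cauchy} to the constant $\theta_\varphi(v)$ and \eqref{eq:kernel} to $v-\theta_\varphi(v)$.

By \eqref{eq:abs} and Lemma \ref{lem:RPF}, $V_n\geq C^{-1}e^{nP}$. So the system is not identically zero.

\medskip\noindent\textbf{Minimality.}
Apply \eqref{eq:equi} to the potential $J^u_f$. Then $\chi=0$ and $P=0$. The limit measure is the SRB measure, which has full support. Let $O\subset M$ be open and non-empty. It follows that for $n$ large, $f^nW_f(x)$ meets $O$ for \emph{every} $x$. In particular every leaf is dense.

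\medskip\noindent\textbf{Full support.}
By continuity, there is a non-empty open set $O$ such that $\mu^\varphi_z(W_f(z))>0$ for all $z\in O$. Let $Y$ be a non-empty open subset of a leaf. Some iterate of $Y$ contains a ball $2W_f(x)$. By the previous step, a further iterate contains $W_f(z)$ for some $z\in O$. By conformality, $Y$ has positive measure. Lemma \ref{lem:nec} now shows that $P^u(\varphi)=P$ and that the system has no atoms.

\medskip\noindent\textbf{Uniqueness of the $u$-equilibrium state.}
A $u$-equilibrium state $\mu$ exists by \cite[Theorem B]{HWZ}. Let $\varphi_1$ be H\"older. For $|s|$ small, $\varphi+s\varphi_1$ satisfies \eqref{eq:gap}, so
$$s\int\varphi_1\,d\mu\leq P^u(\varphi+s\varphi_1)-P^u(\varphi)=P(\varphi+J^c_f+s\varphi_1)-P(\varphi+J^c_f).$$
Differentiating at $s=0$ gives $\mu=\mu_{\varphi+J^c_f}$. \qed

\section{The transverse measure and the proof of Theorem \ref{thm:main}}\label{sec:cs}

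We keep the map $f$ of \S\ref{sec:u} and take $\varphi=0$. Thus $P=P(J^c_f)$, and $e^{S_n\chi}$ is the Jacobian of $f^n$ along $\mathcal W^u$. Write $\mu^u=\mu^0$ and $\theta=\theta_0$. Section \ref{sec:u} already gives \eqref{eq:main}, the existence statement in (1), and minimality. By \eqref{eq:equi} and \eqref{eq:upper}, for every continuous $v$ and every Lipschitz $\psi$ with small support in a leaf $\mathcal W^u(x)$,
\begin{equation}\label{eq:push}
e^{-nP}\int_{\mathcal W^u(f^nx)}(\psi\circ f^{-n})\,v\,d\vol^u\longrightarrow\mu^u_x(\psi)\,\theta(v).
\end{equation}
The function $\psi\circ f^{-n}$ has Lipschitz constant $O(e^{-\lambda n})$ along the leaf, and by Lemma \ref{lem:cover} its support is covered by $O(e^{nP})$ plaques.

\medskip\noindent\textbf{Existence of $\mu^{cs}$.}
Take $\psi\geq0$ with $\mu^u_x(\psi)=1$. In a foliation box, replace $\psi\circ f^{-n}$ on each local leaf with one of its values. This changes the left-hand side of \eqref{eq:push} by $O(e^{-\lambda n})$. So in the box, $\theta$ is a limit of combinations of the volumes of local leaves. Its conditionals are therefore proportional to $\vol^u$. Hence $\theta=\mu^{cs}\otimes\vol^u$ for a transverse measure $\mu^{cs}$. In particular $\theta$ has full support, by minimality.

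For any transverse measure $\mathfrak t$, write $\theta^{\mathfrak t}=\mathfrak t\otimes\vol^u$. A change of variables along the leaves gives
\begin{equation}\label{eq:change}
\theta^{f_*\mathfrak t}(v)=\theta^{\mathfrak t}(\K v).
\end{equation}
Since $\theta(\K v)=e^P\theta(v)$, we get $f_*\mu^{cs}=e^P\mu^{cs}$.

\medskip\noindent\textbf{Unique ergodicity.}
Let $(\psi_i)$ be a finite smooth partition of unity subordinate to small foliation boxes. Let $\tilde\psi_i$ be smooth, with values in $[0,1]$, supported in the same box as $\psi_i$ and equal to $1$ near $\supp\psi_i$. On the local leaves $Y$ which meet $\supp\psi_i$, the integrals $\int_Y\tilde\psi_i\,d\mu^u$ are bounded below. Let $v$ be smooth with $\theta(v)=0$. By \eqref{eq:equi}, as $n\to\infty$, uniformly over all local leaves $Y$ of the box,
$$\Big|\int_Y\psi_i\,\K^nv\Big|\leq o(1)\int_Y\tilde\psi_i\,\K^n1.$$
Let $\mathfrak t$ be any transverse measure. Integrate this inequality against $f^{-n}_*\mathfrak t$ and sum over $i$. By \eqref{eq:change}, we obtain $|\theta^{\mathfrak t}(v)|\leq o(1)\,\theta^{\mathfrak t}(1)$, so $\theta^{\mathfrak t}(v)=0$. Thus $\theta^{\mathfrak t}$ is a multiple of $\theta$, and $\mathfrak t$ is a multiple of $\mu^{cs}$. This proves (2).

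\medskip\noindent\textbf{The product structure.}
By unique ergodicity, exactly one probability measure $\mu$ has conditionals proportional to $\mu^u$, namely the normalized product $\mu^{cs}\otimes\mu^u$. It is invariant, because $f_*$ multiplies the two factors by $e^P$ and $e^{-P}$. Let $\varphi$ be H\"older and small in $C^0$, so that \eqref{eq:gap} holds. By conformality of $\mu^u$, Lemma \ref{lem:cover} and \eqref{eq:upper},
$$\int e^{S_n\varphi}d\mu\leq C\sup_x\int_{W_f(x)}e^{S_n\varphi}d\mu^u_x\leq Ce^{-nP(J^c_f)}V_n(f,\varphi-J^u_f)\leq Ce^{n(P(\varphi+J^c_f)-P(J^c_f))}.$$
Jensen's inequality yields $\int\varphi\,d\mu\leq P(\varphi+J^c_f)-P(J^c_f)$. By differentiability of the pressure, $\mu=\mu_{J^c_f}$. This proves (3).

\medskip\noindent\textbf{Uniqueness of the $u$-system.}
Let $\nu$ be a non-zero continuous $u$-system with $f^*\nu_{f(x)}=e^p\nu_x$. Let $k(y,\cdot)$ be the probability density with respect to $\vol^u$ obtained by normalizing a fixed bump function of the leaf distance to $y$, supported in $W_f(y)$. The function $v(z)=\int k(y,z)\,d\nu_z(y)$ is continuous, non-negative and non-zero, so $\theta(v)>0$. For $\psi$ as in \eqref{eq:push}, the two properties of $\psi\circ f^{-n}$ noted there give
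$$e^{np}\nu_x(\psi)=\nu_{f^nx}(\psi\circ f^{-n})=\int(\psi\circ f^{-n})\,v\,d\vol^u+O(e^{n(P-\lambda)})=e^{nP}\big(\theta(v)\mu^u_x(\psi)+o(1)\big).$$
Hence $p=P$ and $\nu=\theta(v)\mu^u$. This completes the proof of (1). \qed

\section{Proofs of Corollary \ref{cor} and Proposition \ref{prop:example}}\label{sec:last}

\begin{proof}[Proof of Corollary \ref{cor}]
Item (1) follows from the vague convergence of $e^{-nP}(f^n)^*\vol^u$ to $\mu^u_x$. The $u$-Gibbs measures are the $u$-equilibrium states of $J^u_f$ by \cite[Theorem C]{HWZ}, so (2) follows from Theorem \ref{thm:equi}. Under the hypotheses of (3), the first resonance is $e^{P(J^c_f)}$ by \cite[Proposition 3.1]{Hu2}, and we apply \eqref{eq:main}. Finally, the $u$-system of \cite{Hu2} is continuous with a constant dilation factor, and the $cs$-system of \cite{Hu2} defines a transverse measure. So (4) follows from the uniqueness statements in Theorem \ref{thm:main}.
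\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $H$ be the Heisenberg group, that is, $\mathbb R^3$ with the product
$$(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy').$$
The two real embeddings of $\mathbb Z[\sqrt3]$ realize $H(\mathbb Z[\sqrt3])$ as a cocompact lattice in $H\times H$. Let $M$ be the quotient on the left by this lattice, and let $\zeta=2+\sqrt3$. The map which acts by $\mathrm{diag}(\zeta,\zeta,\zeta^2)$ on the first factor, and by its inverse on the second, induces an automorphism $A\in\mathcal A^\infty(M)$ with $(d_s,d_c,d_u)=(3,2,1)$.

Let $X,Y,Z=[X,Y]$ be the standard left-invariant fields of the first factor, which we declare orthonormal. Then $E_c=\langle X,Y\rangle$ and $E_u=\langle Z\rangle$. Each unstable leaf carries the contact form $\varpi$ with kernel $E_c$ and $\varpi(Z)=1$. The center of $H\times H$ projects to an $A$-invariant $2$-torus $\mathbb T$, which is tangent to $Z$ and contains a fixed point.

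Choose a periodic point $q\notin\mathbb T$, of period $k$. Choose a smooth function $G$ whose support avoids $\mathbb T$ and the other points of the orbit of $q$, and such that $G=XG=YG=0$ and $ZG=1$ at $q$. The vector field
$$\Xi=GZ+(YG)X-(XG)Y$$
is tangent to the unstable leaves and vanishes at $q$. Along these leaves, the Lie derivative of $\varpi$ by $\Xi$ is $(ZG)\varpi$. Let $f$ be the time-$s$ map of $\Xi$ followed by $A$, where $s\neq0$ is small.

Then $f\in\mathcal A^\infty(M)$, and $f$ is conjugate to $A$, so $P(0)=4\log\zeta$. The map $f$ preserves the bundles $E_c$ and $E_c\oplus E_u$ of $A$, which are therefore its own center and unstable bundles. Along unstable leaves, $f^*\varpi=e^w\varpi$ for a smooth function $w$. Hence $f^*d\varpi=e^wd\varpi$ on $E_c$. It follows that $J^c_f=-w$ and that the full unstable Jacobian is $e^{2w}$. Thus $P(2J^c_f)=0$.

On $\mathbb T$ we have $w=2\log\zeta$, while the average of $w$ over the orbit of $q$ is $2\log\zeta+s/k$. So $J^c_f$ is not cohomologous to a constant. By strict convexity,
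$$P(J^c_f)<\tfrac12\big(P(0)+P(2J^c_f)\big)=2\log\zeta=P(J^c_A).$$
On the other hand, $f=A$ near $\mathbb T$. So the $Z$-orbits in $\mathbb T$ are strong-unstable leaves of $f$, and they are expanded by $\zeta^2$. Therefore $h^u_{\mathrm{top}}(f)\geq2\log\zeta>P(J^c_f)$. By Lemma \ref{lem:nec} with $\varphi=0$, no continuous, fully supported $u$-system has a constant dilation factor.
\end{proof}

\begin{thebibliography}{UVYY}

\bibitem[ALOS]{ALOS} S. Alvarez, M. Leguil, D. Obata, B. Santiago, \emph{Rigidity of $u$-Gibbs measures near conservative Anosov diffeomorphisms on $\mathbb T^3$}, arXiv:2208.00126.

\bibitem[ACW]{ACW} A. Avila, S. Crovisier, A. Wilkinson, \emph{Minimality of strong foliations of Anosov and partially hyperbolic diffeomorphisms}, arXiv:2504.01088.

\bibitem[Bo]{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

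\bibitem[BFT]{BFT} J. Buzzi, T. Fisher, A. Tahzibi, \emph{A dichotomy for measures of maximal entropy near time-one maps of transitive Anosov flows}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[BSYY]{BSYY} J. Buzzi, Y. Shi, F. Yang, J. Yang, \emph{Margulis measures on expanding foliations: construction and rigidity}, arXiv:2607.13556.

\bibitem[Ch]{Ch} S. Chatterjee, \emph{Stein's method for concentration inequalities}, Probab. Theory Related Fields 138 (2007).

\bibitem[CPZ]{CPZ} V. Climenhaga, Y. Pesin, A. Zelerowicz, \emph{Equilibrium measures for some partially hyperbolic systems}, J. Mod. Dyn. 16 (2020).

\bibitem[EPZ]{EPZ} A. Eskin, R. Potrie, Z. Zhang, \emph{Geometric properties of partially hyperbolic measures and applications to measure rigidity}, arXiv:2302.12981.

\bibitem[FPS]{FPS} T. Fisher, R. Potrie, M. Sambarino, \emph{Dynamical coherence of partially hyperbolic diffeomorphisms of tori isotopic to Anosov}, Math. Z. 278 (2014).

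\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[HHW]{HHW} H. Hu, Y. Hua, W. Wu, \emph{Unstable entropies and variational principle for partially hyperbolic diffeomorphisms}, Adv. Math. 321 (2017).

\bibitem[HWZ]{HWZ} H. Hu, W. Wu, Y. Zhu, \emph{Unstable pressure and $u$-equilibrium states for partially hyperbolic diffeomorphisms}, Ergodic Theory Dynam. Systems 41 (2021); arXiv:1710.02816.

\bibitem[Hu1]{Hu1} T. Humbert, \emph{Unstable entropy for Anosov diffeomorphisms on the $3$-torus}, arXiv:2509.09520.

\bibitem[Hu2]{Hu2} T. Humbert, \emph{Unstable entropy for Anosov diffeomorphisms on tori isotopic to Anosov linear maps}, arXiv:2610.24647.

\bibitem[HSY]{HSY} B. Hunt, T. Sauer, J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

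\bibitem[KH]{KH} V. Kaloshin, B. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007).

\bibitem[Ka]{Ka} A. Katz, \emph{Measure rigidity of Anosov flows via the factorization method}, Geom. Funct. Anal. 33 (2023).

\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, \emph{Dimension formula for random transformations}, Comm. Math. Phys. 117 (1988).

\bibitem[Pe]{Pe} Y. Pesin, \emph{Lectures on partial hyperbolicity and stable ergodicity}, European Mathematical Society, 2004.

\bibitem[Pl]{Pl} J. Plante, \emph{Foliations with measure preserving holonomy}, Ann. of Math. 102 (1975).

\bibitem[Ru]{Ru} D. Ruelle, \emph{Thermodynamic formalism}, Addison-Wesley, 1978.

\bibitem[Si]{Si} Ya. Sinai, \emph{Gibbs measures in ergodic theory}, Russian Math. Surveys 27 (1972).

\bibitem[Sm]{Sm} S. Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. 73 (1967).

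\bibitem[Ts]{Ts} M. Tsujii, \emph{Physical measures for partially hyperbolic surface endomorphisms}, Acta Math. 194 (2005).

\bibitem[UVYY]{UVYY} R. Ures, M. Viana, F. Yang, J. Yang, \emph{Thermodynamical $u$-formalism I: measures of maximal $u$-entropy for maps that factor over Anosov}, arXiv:2011.02637.

\end{thebibliography}

\end{document}
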